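\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sym}{\R^{d\times d}_{\rm sym}}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}

\title[Phase-field approximation of quasistatic crack growth]{Phase-field approximation of quasistatic crack growth in linearized elasticity and viscoelasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{74R10, 74D05, 49J45, 35Q74}
\keywords{Brittle fracture, Ambrosio--Tortorelli functional, viscoelasticity, evolutionary $\Gamma$-convergence, mutual recovery sequences.}

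\begin{document}

\begin{abstract}
We study quasistatic evolutions of the Ambrosio--Tortorelli model of brittle fracture for vector-valued displacements in linearized elasticity, in any dimension and possibly with a viscous strain. We prove that they converge to Francfort--Marigo evolutions with a free crack path when the width of the diffuse crack tends to zero. Strains and surface energies converge at every time. This extends the theorem of Giacomini \cite{Gia} on antiplane shear. The proof uses mutual recovery sequences of the additive type employed by Friedrich and Machill \cite{FrMa} for viscoelastic ribbons, which we construct from a rigidity estimate on unions of cubes. The result also covers the time-incremental scheme, without any relation between the time step and the width of the crack.
\end{abstract}

\maketitle

\section{Introduction}

According to Griffith, a crack advances when the elastic energy it releases pays for the surface it creates. {\sc Francfort and Marigo} \cite{FM} turned this principle into an evolution problem, based on irreversibility, unilateral minimality, and energy balance, which also selects the crack path. Solutions were first constructed in the plane for cracks with a bounded number of components \cite{DT,Ch03}. Arbitrary cracks were then treated in antiplane shear \cite{FL}, in nonlinear elasticity \cite{DFT}, and in planar linearized elasticity \cite{FS}.

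Simulations rarely work with sharp cracks. Following {\sc Bourdin, Francfort, and Marigo} \cite{BFM}, one describes the crack by a phase field $v$ with values in $[0,1]$ and uses the functional of {\sc Ambrosio and Tortorelli} \cite{AT},
\begin{align}\label{eq:AT}
\int \frac{v^2+\eta_\eps}{2}\,\mathbb C e(u):e(u)+\int\Big(\frac{(1-v)^2}{2\eps}+\frac\eps2|\nabla v|^2\Big),\qquad 0<\eta_\eps\ll\eps .
\end{align}
Here $e(u)$ is the symmetric gradient of the displacement, and irreversibility means that $v$ decreases in time. In the static case this approximation is well understood: \eqref{eq:AT} $\Gamma$-converges to the Griffith energy in every dimension \cite{Ch04,Iur,CC19}. However, $\Gamma$-convergence gives no information on the minimization under the constraint imposed by the history of $v$. Convergence of the evolutions was proved by {\sc Giacomini} \cite{Gia} for scalar displacements, where the full gradient is controlled. More recent approximation results concern other models, namely adaptive finite elements in the plane \cite{CFS} and eigenfracture for scalar displacements \cite{DF}. To our knowledge, the convergence of the evolutions for \eqref{eq:AT} itself has remained open, even for $d=2$.

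In this paper we prove this convergence in every dimension $d\ge2$, with no bound on the displacements and no assumption on the crack path. We allow the material to be viscoelastic. The elastic density is then replaced by a quadratic form $W(e(u),p)$, and the viscous strain $p$ follows the gradient flow
\begin{align}\label{eq:flow}
\dot p=-\beta\,\partial_pW(e(u),p),\qquad\beta\ge0 .
\end{align}
The choice $\beta=0$ gives back \eqref{eq:AT}. We refer to \cite{DAK} for phase-field models of viscoelastic fracture.

Our strategy comes from the work of {\sc Friedrich and Machill} \cite{FrMa} on viscoelastic ribbons. They express the slope of the energy as a supremum over competitors and obtain its lower semicontinuity from \emph{mutual recovery sequences}, a notion which goes back to \cite{MRS}. Their competitor is the given sequence plus a strongly converging correction. It therefore has the same oscillations as the given sequence, and the difference of the two quadratic energies converges although the energies themselves need not. In our problem, unilateral minimality is a bound on a global slope, with the area of the new crack in the role of the distance. We test it with $u_\eps+\zeta_\eps$, where $\zeta_\eps$ has strongly converging strain outside the diffuse crack. For $\beta>0$ this form of the competitor is essential, since the energy contains the product of $e(u_\eps)$ and $p_\eps$, and a priori both converge only weakly.

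The main work lies in the construction of $\zeta_\eps$. On the crack that is already present, $\zeta_\eps$ must be able to open at almost no cost. Hence we have to show that the diffuse crack nearly disconnects its two sides. In \cite{FL,Gia} this is done with level sets of the displacement, which are not controlled by $e(u)$. The substitute in \cite{FS} rests on a planar piecewise Korn inequality for sharp cracks \cite{Fri}. For a phase field there is a further obstacle: it does not suffice that the remaining connections have small area, because cutting a connection of diameter $r\ll\eps$ costs much more than $r^{d-1}$.

We proceed in three steps. First, we find a mesh size $h$ comparable to $\eps$ such that, after a cheap modification, the phase field vanishes on all cells on which Korn's inequality is not available (Lemma~\ref{lem:grid}). Second, we remove the weakly attached parts of the remaining cells by minimizing a weighted perimeter. On what is left, an induction over scales shows that the displacement at \emph{every} point is close to a rigid motion which describes it on a large set nearby (Proposition~\ref{prop:rigid}). Third, near a typical point of the limiting crack only two such motions can occur, and this separates the two sides exactly (Proposition~\ref{prop:sep}). The use of a perimeter minimization to improve the connectivity of a set is inspired by \cite{DS} and by the trimming of graphs in \cite{SW}. The truncation of small values of the phase field is in the spirit of \cite{Gia}, and the final transfer of jumps by reflection is that of \cite{FL}.

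The paper is organized as follows. Section~\ref{sec:model} introduces the two models and states the main results, and Section~\ref{sec:prel} recalls the tools from the literature. Section~\ref{sec:rigid} contains the rigidity estimate. In Section~\ref{sec:relation} we relate diffuse and sharp cracks and construct the mutual recovery sequences. The main results are proved in Section~\ref{sec:proofs}, and two approximation lemmas in Appendix~\ref{sec:app}.

\subsection*{Notation}
We refer to \cite{AFP} for $SBV$, sets of finite perimeter, and Caccioppoli partitions, and to \cite{DM} for $GSBD$. The exponent $2$ in $SBV^2$ and $GSBD^2$ means that $\nabla u$, respectively $e(u)$, is in $L^2$ and that the jump set $J_u$ has finite $\Hd$-measure. Inclusions between cracks are understood up to $\Hd$-null sets. If $Q$ is a cube or a ball, $\lambda Q$ is its concentric dilation by the factor $\lambda$, and $Q^\circ$ is its interior. A \emph{rigid motion} is an affine map $a$ with $e(a)=0$. If $a\ne0$, its zero set is empty or an affine subspace of dimension at most $d-2$. For affine $a$, $\lambda\ge1$, and $A\subset Q$ with $|A|\ge c|Q|$ we will often use
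\begin{align}\label{eq:affine}
\|a\|_{L^\infty(\lambda Q)}\le C(c,d)\,\lambda\,|A|^{-1/2}\|a\|_{L^2(A)}.
\end{align}

\section{The model and main results}\label{sec:model}

\subsection{The phase-field setting}
Let $\Omega\subset\R^d$, $d\ge2$, be a bounded Lipschitz domain, and let $g\in W^{1,1}(0,T;H^1(\Omega;\R^d))$ be the boundary displacement. Let $W$ be a positive definite quadratic form on $\Sym\times\Sym$, and let $\beta\ge0$. The standard linear solid corresponds to $W(e,p)=\frac12\mathbb C(e-p):(e-p)+\frac12\mathbb Hp:p$. We fix $0<\eta_\eps\le\eps\le1$ with $\eta_\eps/\eps\to0$ as $\eps\to0$.

The phase field is also defined outside $\Omega$, so that cracks along $\partial\Omega$ receive their full cost. We set $\V:=\{v\colon\R^d\to[0,1]:1-v\in H^1(\R^d)\}$ and
\begin{align*}
\mu_\eps(v):=\Big(\frac{(1-v)^2}{2\eps}+\frac\eps2|\nabla v|^2\Big)\mathcal L^d,\qquad S_\eps(v):=\mu_\eps(v)(\R^d).
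\end{align*}
Note that $\mu_\eps(\min\{v,v'\})\le\mu_\eps(v)+\mu_\eps(v')$. The energy is
\begin{align*}
E_\eps(u,p,v):=\int_\Omega(v^2+\eta_\eps)\,W(e(u),p)+S_\eps(v).
\end{align*}
For a compact set $\Sigma$ we define the optimal profile
\begin{align*}
y_\eps[\Sigma]:=1-\exp\big(-\eps^{-1}(\dist(\cdot,\Sigma)-\sqrt{\eps\eta_\eps})^+\big),\qquad y_\eps[\emptyset]:=1 .
\end{align*}
We allow for an initial crack $\Gamma_0\subset\overline\Omega$. We assume that $\Gamma_0$ is a compact subset of a finite union of Lipschitz hypersurfaces, and that up to a null set it is the jump set of some $z^0\in W^{1,\infty}(\R^d\setminus\Gamma_0;\R^d)$ vanishing outside $\Omega$. Examples are the empty set, a polyhedral notch, and the closure of a relatively open part of $\partial\Omega$ with $\Hd$-negligible relative boundary. In the last case that part of the boundary is traction free in the limit.

\begin{definition}[Phase-field evolutions]\label{def:pf}
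A bounded measurable map $t\mapsto(u(t),p(t),1-v(t))$ from $[0,T]$ to $H^1(\Omega;\R^d)\times L^2(\Omega;\Sym)\times H^1(\R^d)$, with $u(t)\in g(t)+H^1_0(\Omega;\R^d)$ and $v(t)\in\V$, is an \emph{$\eps$-evolution with tolerance $\delta\ge0$} if the following hold for all $t$.
\begin{itemize}
\item[(i)] (Irreversibility) $v(t)\le v(s)\le y_\eps[\Gamma_0]$ for $s\le t$.
\item[(ii)] (Flow rule) $p$ is absolutely continuous, solves \eqref{eq:flow}, and $p(0)=0$.
\item[(iii)] (Stability) $E_\eps(u(t),p(t),v(t))\le E_\eps(\tilde u,p(t),\tilde v)+\delta$ for all $\tilde u\in g(t)+H^1_0(\Omega;\R^d)$ and all $\tilde v\in\V$ with $\tilde v\le v(t)$. For $t=0$ this holds for all $\tilde v\le y_\eps[\Gamma_0]$.
\item[(iv)] (Energy inequality) With the derivatives of $W$ evaluated at $(e(u),p)$,
\begin{align*}
E_\eps(u(t),p(t),v(t))\le E_\eps(u(0),0,v(0))+\int_0^t\!\!\int_\Omega(v^2+\eta_\eps)\big(\partial_eW:e(\dot g)-\beta|\partial_pW|^2\big)+\delta .
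\end{align*}
\end{itemize}
\end{definition}

For $\delta=\beta=0$ this includes the usual energetic solutions for \eqref{eq:AT}. The tolerance allows us to cover the \emph{incremental scheme} as well. Let $\tau>0$, $t_k=k\tau$, $v^{-1}:=y_\eps[\Gamma_0]$, and $p(0):=0$. Given $v^{k-1}$ and $p(t_k)$, choose
\begin{align}\label{eq:scheme}
(u^k,v^k)\in\operatorname{argmin}\big\{E_\eps(u,p(t_k),v):u\in g(t_k)+H^1_0(\Omega;\R^d),\ v\in\V,\ v\le v^{k-1}\big\}.
\end{align}
For $t\in[t_k,t_{k+1})$ set $v(t):=v^k$ and $u(t):=u^k+g(t)-g(t_k)$, and continue $p$ by solving \eqref{eq:flow}.

\subsection{The sharp setting}
Fix an open cube $\Omega'\supset\overline\Omega$ and let
\begin{align*}
\X:=\{\zeta\in GSBD^2(\Omega'):\zeta=0\text{ a.e.\ in }\Omega'\setminus\Omega\}.
\end{align*}
The jump set of $\zeta\in\X$ contains the part of $\partial\Omega$ on which the boundary condition is violated. Functions in $\X$ or in $H^1_0(\Omega;\R^d)$ are extended by zero to $\R^d$.

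\begin{definition}[Griffith evolutions]\label{def:gr}
A map $t\mapsto(u(t),p(t),\Gamma(t))$, with $u(t)-g(t)\in\X$, with $t\mapsto e(u(t))$ bounded and measurable in $L^2$, and with rectifiable sets $\Gamma(t)\subset\overline\Omega$ of finite measure, is a \emph{Griffith evolution} if the following hold for all $t$. We write $\mathcal E(t):=\int_\Omega W(e(u(t)),p(t))+\Hd(\Gamma(t))$.
\begin{itemize}
\item[(i)] (Irreversibility) $\Gamma_0\subset\Gamma(s)\subset\Gamma(t)$ for $s\le t$, and $J_{u(t)-g(t)}\subset\Gamma(t)$.
\item[(ii)] (Flow rule) $p$ is absolutely continuous in $L^2$, solves \eqref{eq:flow}, and $p(0)=0$.
\item[(iii)] (Stability) For all $\zeta\in\X$,
\begin{align}\label{eq:stab}
\int_\Omega W(e(u(t)),p(t))\le\int_\Omega W(e(u(t))+e(\zeta),p(t))+\Hd(J_\zeta\setminus\Gamma(t)),
\end{align}
and $\mathcal E(0)\le\int_\Omega W(e(g(0))+e(\zeta),0)+\Hd(J_\zeta\cup\Gamma_0)$.
\item[(iv)] (Energy balance) $\mathcal E(t)=\mathcal E(0)+\int_0^t\!\int_\Omega\big(\partial_eW:e(\dot g)-\beta|\partial_pW|^2\big)$.
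\end{itemize}
\end{definition}

For $\beta=0$ this is the Francfort--Marigo model in the weak formulation of \cite{FS}.

\subsection{Main results}

\begin{theorem}[Convergence of phase-field evolutions]\label{thm:main}
Let $\eps_n\to0$ and $\delta_n\to0$. Let $(u_n,p_n,v_n)$ be $\eps_n$-evolutions with tolerance $\delta_n$, and set $c_n(t):=(v_n(t)^2+\eta_{\eps_n})^{1/2}$. Then there are a subsequence and a Griffith evolution $(u,p,\Gamma)$ such that for every $t\in[0,T]$ the following hold.
\begin{itemize}
\item[(i)] {\rm(Strains)} $c_n(t)e(u_n(t))\to e(u(t))$ and $c_n(t)p_n(t)\to p(t)$ strongly in $L^2(\Omega;\Sym)$.
\item[(ii)] {\rm(Cracks)} $S_{\eps_n}(v_n(t))\to\Hd(\Gamma(t))$, and the measures $\mu_{\eps_n}(v_n(t))$ converge weakly$^*$ to $\Hd|_{\Gamma(t)}$.
\item[(iii)] {\rm(Displacements)} Along a further subsequence, which may depend on $t$, there are a Caccioppoli partition $(P_j)_{j\ge0}$ of $\Omega'$, with interfaces in $\Gamma(t)$ and $\Omega'\setminus\Omega\subset P_0$, and rigid motions $a_n^j$ with $a_n^0=0$, such that $u_n(t)-a_n^j\to u(t)$ in measure on $P_j\cap\Omega$.
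\end{itemize}
\end{theorem}

The rigid motions in (iii) account for pieces which have broken off. The limiting evolution is constructed in the proof, so no existence theory for the sharp model is used.

\begin{theorem}[The incremental scheme]\label{thm:scheme}
The scheme \eqref{eq:scheme} is well defined and produces an $\eps$-evolution with a tolerance $\delta(\tau)$ which is independent of $\eps$ and tends to zero with $\tau$. Hence Theorem~\ref{thm:main} applies to it for arbitrary null sequences $(\eps_n)_n$ and $(\tau_n)_n$.
\end{theorem}

Both theorems concern global minimizers. We make no claim about critical points or alternate minimization, and we do not impose a non-interpenetration condition.

\section{Preliminaries}\label{sec:prel}

We use three results on $GSBD^2$. In all of them, $D\subset\R^d$ is a bounded Lipschitz domain.

\begin{theorem}[Korn's inequality for small jump sets, \cite{CCS}]\label{thm:korn}
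There is $C_D>0$ such that for each $u\in GSBD^2(D)$ there are a set of finite perimeter $\omega\subset D$ and $\bar u\in H^1(D;\R^d)$ with $\bar u=u$ in $D\setminus\omega$ and
\begin{align*}
\Hd(\partial^*\omega)+|\omega|^{\frac{d-1}d}\le C_D\Hd(J_u),\qquad\|e(\bar u)\|_{L^2(D)}\le C_D\|e(u)\|_{L^2(D)}.
\end{align*}
\end{theorem}

By the classical Korn inequality and scaling, on a cube $Q$ of side $r$ we obtain a rigid motion $a$ and a set $\omega$ with
\begin{align}\label{eq:KP}
|\omega|\le C\,\Hd(J_u)^{\frac d{d-1}},\qquad\|u-a\|_{L^2(Q\setminus\omega)}\le Cr\|e(u)\|_{L^2(Q)}.
\end{align}
An estimate of this kind was first proved in \cite{CCF}.

\begin{theorem}[Compactness, {\cite[Theorem 1.1]{CC23}}]\label{thm:comp}
Let $(u_n)_n\subset GSBD^2(D)$ with $\|e(u_n)\|_{L^2}+\Hd(J_{u_n})$ bounded. Along a subsequence there are a Caccioppoli partition $(P_j)_j$ of $D$, rigid motions $a_n^j$, and $u\in GSBD^2(D)$ such that $|a_n^i-a_n^j|\to\infty$ a.e.\ for $i\ne j$, $u_n-a_n^j\to u$ a.e.\ in $P_j$, and $e(u_n)\rightharpoonup e(u)$ in $L^2$.
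\end{theorem}

\begin{theorem}[Density, {\cite[Theorem 1.1]{CC19}}]\label{thm:dens}
For $u\in GSBD^2(D)$ there are $u_k\in SBV^2(D;\R^d)\cap L^\infty$ such that $u_k\to u$ in measure, $e(u_k)\to e(u)$ in $L^2$, and $\Hd(J_{u_k}\triangle J_u)\to0$.
\end{theorem}

We also need two classical facts on the scalar functional \cite{AT}. If $\Sigma$ is a compact subset of a finite union of Lipschitz hypersurfaces, its Minkowski content equals $\Hd(\Sigma)$ \cite[3.2.39]{Fed}, and therefore
\begin{align}\label{eq:profile}
S_\eps(y_\eps[\Sigma])\to\Hd(\Sigma)\qquad\text{as }\eps\to0 .
\end{align}
Moreover, if $B$ is a ball, $\varphi_n\in H^1(B)$, $\varphi_n\to\chi_E$ in $L^1(B)$, and $v_n\nabla\varphi_n=0$, then
\begin{align}\label{eq:ATliminf}
\Hd(\partial^*E\cap B)\le\liminf_{n\to\infty}\mu_{\eps_n}(v_n)(B).
\end{align}
From now on $\eps_n\to0$ is fixed, and we write $\eta_n$, $\mu_n$, $S_n$, $E_n$ for $\eta_{\eps_n}$, $\mu_{\eps_n}$, $S_{\eps_n}$, $E_{\eps_n}$. The next two lemmas are proved in Appendix~\ref{sec:app}.

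\begin{lemma}[Density with boundary values]\label{lem:dens}
For $\zeta\in\X$ and $\theta>0$ there is $\zeta'\in\X\cap SBV^2\cap L^\infty$ with $\|e(\zeta')-e(\zeta)\|_{L^2}+\Hd(J_{\zeta'}\setminus J_\zeta)\le\theta$.
\end{lemma}

\begin{lemma}[Recovery sequences in $SBV$]\label{lem:rec}
Let $z\in SBV^2(\R^d;\R^d)\cap L^\infty$ vanish outside a bounded Lipschitz domain $D$, and let $\theta>0$. Then there are $Z\in L^2(\R^d;\R^{d\times d})$ with $\|Z-\nabla z\|_{L^2}\le\theta$, uniformly bounded Lipschitz functions $z_n$ with compact support in $D$, and $y_n\in\V$ such that
\begin{align*}
\nabla z_n=Z\ \text{ a.e.\ on }\{y_n>0\},\qquad\eta_n\|\nabla z_n\|^2_{L^2}\to0,\qquad\limsup_{n\to\infty}S_n(y_n)\le\Hd(J_z)+\theta .
\end{align*}
\end{lemma}

Finally, a bound on $S_n(v_n)$ implies $v_n\to1$ in measure. We will combine this with the following elementary fact: if $X_n\rightharpoonup X$ in $L^2(\Omega)$ and $(\gamma_n)_n$ is bounded in $L^\infty$, then
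\begin{align}\label{eq:weight}
\gamma_n\to1\text{ in measure}\quad\Longrightarrow\quad\gamma_nX_n\rightharpoonup X\text{ in }L^2(\Omega).
\end{align}

\section{Rigidity on unions of cubes}\label{sec:rigid}

Fix $h>0$. A \emph{cube of level $k\ge0$} is a set $2^kh(z+[0,1]^d)$ with $z\in\Z^d$. Cubes of level $0$ are called \emph{cells}, and unions of cells are called \emph{cell sets}. Differences and intersections of cell sets are taken cell by cell. For $f\in C^1_c(\R^d;\R^d)$ and a cell set $S$ we put
\begin{align*}
m(S):=\sum_{q\subset S}h^d\max_q|e(f)|^2\ge\int_S|e(f)|^2 .
\end{align*}

\begin{proposition}[Rigidity after trimming]\label{prop:rigid}
For each $\vartheta\in(0,1)$ there are $L,\Lambda,r_0>0$, depending only on $d$ and $\vartheta$, with the following property. Let $h\le r_0$, let $G$ be a cell set with bounded complement, and let $f\in C_c^1(\R^d;\R^d)$. Then there is a cell set $U\subset G$ with
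\begin{align}\label{eq:cut}
\Hd(\partial U\setminus\partial G)+|G\setminus U|\le\vartheta\big(\Hd(\partial G)+m(G)\big)
\end{align}
such that for every $x\in U$ and every $r\in[h,r_0]$ there is a rigid motion $a$ with $a(x)=f(x)$ and
\begin{align}\label{eq:attach}
\big|\{y\in B_{Lr}(x):|f(y)-a(y)|\le\Lambda\sqrt r\}\big|\ge2^{-d-1}r^d .
\end{align}
\end{proposition}

In this section, $C_\vartheta$ denotes constants depending only on $d$ and $\vartheta$.

\subsection{Trimming}
For cell sets $S\subset U$, let $P_U(S)$ be the total area of the faces between a cell of $S$ and a cell of $U\setminus S$.

\begin{lemma}[The trimmed set]\label{lem:trim}
There is a cell set $U\subset G$ satisfying \eqref{eq:cut} and the following.
\begin{itemize}
\item[(i)] If $Q$ is a cube of side $r\le1$ which is a cell set, then $\Hd(\partial U\cap Q^\circ)+m(U\cap Q)\le(2d+1)\vartheta^{-1}r^{d-1}$.
\item[(ii)] If $S\subset U$ is a cell set with $|S|\le(\vartheta/2)^d$, then $|S|^{\frac{d-1}d}\le4\vartheta^{-1}P_U(S)$.
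\end{itemize}
\end{lemma}

\begin{proof}
We minimize
\begin{align*}
\mathcal F(U):=\Hd(\partial U\setminus\partial G)+|G\setminus U|+\vartheta\big(\Hd(\partial U\cap\partial G)+m(U)\big)
\end{align*}
among cell sets $U\subset G$. Since $\mathcal F$ takes only finitely many values below $\mathcal F(G)$, there is a minimizer $U$, and $\mathcal F(U)\le\mathcal F(G)$ gives \eqref{eq:cut}. Comparing $U$ with $U\setminus S$ for a bounded cell set $S\subset U$, we find
\begin{align}\label{eq:compare}
\vartheta\,\Hd(\partial S\cap\partial U)+\vartheta\,m(S)\le P_U(S)+|S| .
\end{align}
The choice $S=U\cap Q$ gives (i). By the isoperimetric inequality and \eqref{eq:compare},
$|S|^{\frac{d-1}d}\le\Hd(\partial S)\le2\vartheta^{-1}P_U(S)+\vartheta^{-1}|S|$.
The last term can be absorbed if $|S|^{1/d}\le\vartheta/2$, which proves (ii).
\end{proof}

We keep this set $U$ and put $c_1:=(2^{-d-4}\vartheta)^d$. We choose $c_0=c_0(d,\vartheta)>0$ so small that, for every cube $Q$ of side $r$ with
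\begin{align}\label{eq:small}
\Hd(\partial U\cap Q^\circ)\le c_0r^{d-1},
\end{align}
both $\min\{|Q\cap U|,|Q\setminus U|\}$ and the measure of the exceptional set in \eqref{eq:KP} for $f\chi_U$ are at most $c_1|Q|/8$. The first bound uses the relative isoperimetric inequality. A cube of level $k$ and side $r\le1$ is called \emph{solid} if it satisfies \eqref{eq:small} and $|Q\cap U|\ge|Q|/2$. By \eqref{eq:KP} and Lemma~\ref{lem:trim}(i), we can fix for each solid cube a rigid motion $a_Q$ and a set $\omega_Q\supset Q\setminus U$ such that
\begin{align}\label{eq:solid}
|\omega_Q|\le\tfrac14c_1|Q|\le\tfrac1{10}|Q|,\qquad\|f-a_Q\|_{L^2(Q\setminus\omega_Q)}\le C_\vartheta\,r^{\frac{d+1}2}.
\end{align}
Every cell $q\subset U$ is solid. Korn's inequality with an exponent larger than $d$ gives a rigid motion whose uniform distance from $f$ on $q$ is at most $Ch\max_q|e(f)|\le C_\vartheta\sqrt h$. With \eqref{eq:affine} and \eqref{eq:solid} this yields
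\begin{align}\label{eq:cell}
|f-a_q|\le C_\vartheta\sqrt h\qquad\text{on }q .
\end{align}

\subsection{Induction over scales}
We fix a power of two $R\ge2(2d+1)/(\vartheta c_0c_1)$, an integer $\ell\ge2\sqrt d\,R$, and $r_0:=\vartheta/(8R)$. For $\Lambda>0$ and $r_k:=2^kh$ we consider the statement
\begin{itemize}
\item[$({\rm A}_k)$] for every $x\in U$ there is a solid cube $Q$ of level $k$ with $\dist(x,Q)\le\ell r_k$ and $|f(x)-a_Q(x)|\le\Lambda\sqrt{r_k}$.
\end{itemize}
The point of the next lemma is that the error made in passing to the next level is small \emph{compared with} $\Lambda$.

\begin{lemma}[Passage to the next level]\label{lem:link}
For each $\gamma>0$ there is $\Lambda_0=\Lambda_0(d,\vartheta,\gamma)$ with the following property. Suppose that $\Lambda\ge\Lambda_0$, that $r_k\le r_0$, and that $({\rm A}_0),\dots,({\rm A}_k)$ hold. Then for every solid cube $Q$ of level $k$ there is a solid cube $Q'$ of level $k+1$ with $\operatorname{diam}(Q\cup Q')\le\ell r_k$ and
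$\|a_{Q'}-a_Q\|_{L^\infty(Q')}\le\gamma\Lambda\sqrt{r_k}$.
\end{lemma}

\begin{proof}
Suppose that the assertion fails along a sequence of configurations with $\Lambda_n\to\infty$. We move the origin to a vertex of the grid of level $k+1$ and divide lengths by $r_k$, in such a way that $Q$ becomes a unit cube in $[0,2]^d$. Along a subsequence this cube is independent of $n$. The cells now have side $h_n=2^{-k_n}$. We subtract $a_Q$ from $f$ and from all rigid motions $a_{Q'}$, and divide them by $\Lambda_n\sqrt{r_k}$. We call the resulting function $f_n$ and the rescaled set $U_n$, and we keep the notation $a_{Q'}$, $\omega_{Q'}$. Let $Q_\rho:=[-\rho,\rho]^d$. By Lemma~\ref{lem:trim}(i) and \eqref{eq:solid},
\begin{align}\label{eq:resc1}
\Hd(\partial U_n\cap Q_{2R}^\circ)+\Lambda_n^2\int_{U_n\cap Q_{2R}}|e(f_n)|^2\le C_\vartheta,\qquad\|f_n-a_{Q'}\|_{L^2(Q'\setminus\omega_{Q'})}\le\frac{C_\vartheta}{\Lambda_n}
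\end{align}
for all solid cubes $Q'$ of side at most $2$. Moreover $a_Q=0$. The induction hypothesis says that for every dyadic $s\in[h_n,1]$ and every $x\in U_n$ there is a solid cube $Q'$ of side $s$ with
\begin{align}\label{eq:resc2}
\dist(x,Q')\le\ell s,\qquad|f_n(x)-a_{Q'}(x)|\le\sqrt s .
\end{align}
Let $\delta\in(0,\vartheta/16)$. In Steps 1 and 2 we construct, for large $n$ in a subsequence, a cell set $S\subset U_n\cap Q_R$ with
\begin{align}\label{eq:S}
|f_n|\le\delta\ \text{ on }S,\qquad|S\cap Q|\ge\tfrac12,\qquad P_{U_n\cap Q_R}(S)\le\delta .
\end{align}
We may assume that $h_n$ is constant or tends to zero.

\smallskip
\noindent\emph{Step 1: Constant cell size.} We may assume that $U_n\cap Q_R$ is independent of $n$. By \eqref{eq:cell}, $f_n-a_q\to0$ uniformly on each of its cells $q$. If two of these cells share a face, then $a_q-a_{q'}\to0$ on that face, since $f_n$ is continuous. A rigid motion is determined by its values on a face, so $a_q-a_{q'}\to0$. Hence on each class of cells connected through faces, $f_n$ differs from a single rigid motion by a quantity tending to zero uniformly. Along a subsequence, this motion either tends to zero or stays bounded away from zero. Let $S$ be the union of the classes of the first kind. Since $f_n\to0$ in $L^2(Q\setminus\omega_Q)$, the other classes meet $Q\setminus\omega_Q$ in a set of vanishing measure, by \eqref{eq:affine}. Thus \eqref{eq:S} holds for large $n$.

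\smallskip
\noindent\emph{Step 2: Vanishing cell size.} Let $F_n:=f_n$ in $U_n$ and $F_n:=e_1$ elsewhere. By \eqref{eq:resc1}, Theorem~\ref{thm:comp} applies to $\Lambda_nF_n$ on $Q_{2R}^\circ$. After dividing by $\Lambda_n$, we obtain a Caccioppoli partition $(P_j)_{j\ge1}$ and rigid motions $a_n^j$ with $F_n-a_n^j\to0$ a.e.\ in $P_j$. Let $\|\cdot\|$ denote the supremum norm on $Q_{2R}$. After a diagonal extraction, each index $j$ is of one of two types. Either $a_n^j\to0$ (\emph{first type}), or $\liminf_n\|a_n^j\|>0$ and $a_n^j/\|a_n^j\|$ converges to a nonzero rigid motion, whose zero set we call $N_j$ (\emph{second type}). Let $P^0$ be the union of the sets of the first type. Then $F_n\to0$ a.e.\ in $P^0$, and $\liminf_n|F_n|>0$ a.e.\ outside $P^0$. As $F_n\to0$ in $L^2(Q\setminus\omega_Q)$, we get $|P^0\cap Q|\ge\frac9{10}$.

We now choose $J$, $\rho$, $t$, and $s$, in this order and independently of $n$. Let $T_J:=\bigcup_{j>J}P_j$. The perimeter of $T_J$ in $\R^d$ tends to zero as $J\to\infty$. Let $(Q_i)_i$ be the maximal dyadic cubes in which $T_J$ has density at least $2^{-d-1}$. By maximality this density is at most $\frac12$. The relative isoperimetric inequality therefore gives $\sum_i\Hd(\partial Q_i)\le C\Hd(\partial^*T_J)$. We fix $J$ so large that the cubes $(2\ell+3)Q_i$ have total perimeter at most $\delta/2$ and total volume at most $\frac1{10}$.

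Next, let $Y_1$ be the union of the dyadic cubes of side $\rho$ which meet $Q_R$ and have distance at most $\rho$ from some $N_j$ with $j\le J$. There are at most $CJ(R/\rho)^{d-2}$ of them. For small dyadic $\rho$ they have total perimeter at most $\delta/2$ and total volume at most $\frac1{10}$. We can then fix $t\in(0,\delta)$ such that, for large $n$,
\begin{align}\label{eq:gap}
|a_n^j|\ge4t\quad\text{on }Q_R\setminus Y_1\qquad\text{for all $j\le J$ of the second type.}
\end{align}
Finally, we take a dyadic $s$ with $\sqrt s\le t/2$ and $(\ell+1)s\le1$. Let $Y$ be the union of $Y_1$ and of those cubes $(2\ell+3)Q_i$ for which $Q_i$ has side at least $s$. For large $n$, $Y$ is a cell set with $\Hd(\partial Y)\le\delta$ and $|Y|\le\frac15$.

We claim that for large $n$
\begin{align}\label{eq:novalue}
|f_n(x)|\notin[t,2t]\qquad\text{for all points $x$ of $U_n$ and $Q_R$ which do not lie in $Y$.}
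\end{align}
Let $Q'$ be the cube given by \eqref{eq:resc2} for such a point $x$. It is not contained in any $Q_i$, since otherwise $x\in Y$. Hence $|Q'\cap T_J|<|Q'|/2$. By \eqref{eq:solid} there is $j\le J$ such that $P_j\cap Q'\setminus\omega_{Q'}$ has measure at least $2|Q'|/(5J)$. On this set both $f_n-a_{Q'}$ and $f_n-a_n^j$ tend to zero in measure, so \eqref{eq:affine} gives $\|a_{Q'}-a_n^j\|=o(1)$. This is uniform in $x$, because only finitely many $Q'$ and $j$ occur. Thus $|f_n(x)-a_n^j(x)|\le t/2+o(1)$. If $j$ is of the first type, then $|f_n(x)|<t$. If it is of the second type, then $|f_n(x)|>2t$ by \eqref{eq:gap}. This proves \eqref{eq:novalue}.

By continuity, on each cell of $(U_n\cap Q_R)\setminus Y$ we have either $|f_n|\le t$ or $|f_n|\ge2t$, and cells of different kinds do not touch. Let $S$ be the union of the cells of the first kind. Then $P_{U_n\cap Q_R}(S)\le\Hd(\partial Y)\le\delta$, and $|S\cap Q|\ge|P^0\cap Q|-|Y|-o(1)\ge\frac12$. This is \eqref{eq:S}.

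\smallskip
\noindent\emph{Step 3: The set $S$ is large.} Let $V(\rho):=|S\cap Q_\rho|$, and let $\rho\in[2,R/2]$ be dyadic. Among $\rho'\in\{\rho,\rho+h_n,\dots,2\rho-h_n\}$ there is one with $V(\rho'+h_n)-V(\rho')\le h_nV(2\rho)/\rho$. For this $\rho'$ we have $P_{U_n}(S\cap Q_{\rho'})\le\delta+V(2\rho)/\rho$. By the choice of $r_0$, Lemma~\ref{lem:trim}(ii) applies, and its conclusion is invariant under scaling. Hence
\begin{align*}
V(\rho)^{\frac{d-1}d}\le4\vartheta^{-1}\big(\delta+V(2\rho)/\rho\big).
\end{align*}
Since $V(\rho)\ge\frac12$ and $\delta\le\vartheta/16$, it follows that $V(2\rho)\ge\frac\vartheta8\rho V(\rho)^{\frac{d-1}d}$. For the density $D(\rho):=V(\rho)/|Q_\rho|$ this reads $D(2\rho)\ge c_1^{1/d}D(\rho)^{\frac{d-1}d}$. As $D(2)\ge c_1$, we obtain $|S|\ge c_1|Q_R|$ by iteration.

\smallskip
\noindent\emph{Step 4: Conclusion.} The cube $Q_R$ consists of $R^d$ grid cubes of side $2$. By Lemma~\ref{lem:trim}(i) and the choice of $R$, at most $c_1R^d/2$ of them violate \eqref{eq:small}. So one of them, say $Q'$, satisfies \eqref{eq:small} and $|S\cap Q'|\ge c_1|Q'|/2$. By the choice of $c_0$ it is solid. The set $S\cap Q'\setminus\omega_{Q'}$ has measure at least $c_1|Q'|/4$. From \eqref{eq:affine}, \eqref{eq:resc1}, and \eqref{eq:S} we deduce $\|a_{Q'}\|_{L^\infty(Q')}\le C_\vartheta\delta+o(1)$. For small $\delta$ and large $n$ this is less than $\gamma$. Since $\operatorname{diam}Q_R\le\ell$, we have reached a contradiction.
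\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
By \eqref{eq:cell}, $({\rm A}_0)$ holds if $\Lambda\ge C_\vartheta$. Assume $({\rm A}_0),\dots,({\rm A}_k)$ with $r_k\le r_0$. Let $x\in U$, let $Q$ be given by $({\rm A}_k)$, and let $Q'$ be given by Lemma~\ref{lem:link}. Then $\dist(x,Q')\le2\ell r_k=\ell r_{k+1}$, and by \eqref{eq:affine}
\begin{align*}
|f(x)-a_{Q'}(x)|\le(1+C\ell\gamma)\Lambda\sqrt{r_k}.
\end{align*}
We choose $\gamma$ with $1+C\ell\gamma\le\sqrt2$ and then $\Lambda\ge\max\{\Lambda_0,C_\vartheta\}$. This gives $({\rm A}_{k+1})$.

Given $r\in[h,r_0]$, take $k$ with $r/2<r_k\le r$ and the cube $Q$ from $({\rm A}_k)$. By \eqref{eq:solid} and Chebyshev's inequality, $|f-a_Q|\le C_\vartheta\sqrt r$ on at least half of $Q$. Hence $a:=a_Q+f(x)-a_Q(x)$ satisfies \eqref{eq:attach} with $L:=\ell+d$ and a larger $\Lambda$.
\end{proof}

\section{Relation between diffuse and sharp cracks}\label{sec:relation}

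\subsection{Compactness}
Throughout this section, $(v_n)_n\subset\V$ is a sequence with $S_n(v_n)$ bounded.

\begin{definition}[Cracks carried by phase fields]\label{def:carry}
A sequence $(w_n)_n\subset H_0^1(\Omega;\R^d)$ \emph{generates} the pair $(w,K)$, where $w\in\X$, if $v_ne(w_n)\rightharpoonup e(w)$ in $L^2(\Omega)$ and if there are a Caccioppoli partition $(P_j)_{j\ge0}$ of $\Omega'$ with $\Omega'\setminus\Omega\subset P_0$ and rigid motions $a_n^j$ with $a_n^0=0$ such that
\begin{gather*}
\|a_n^i-a_n^j\|_{L^\infty(\Omega')}\to\infty\ \text{ for }i\ne j,\qquad w_n-a_n^j\to w\ \text{ in measure on }P_j,\\
K=J_w\cup\bigcup\nolimits_j(\partial^*P_j\cap\Omega').
\end{gather*}
We say that $(v_n)_n$ \emph{carries} $\Gamma$ if $\Gamma$ is a countable union of sets $K$ generated in this way.
\end{definition}

Each such $K$ is rectifiable, has finite measure, and lies in $\overline\Omega$. The property of carrying $\Gamma$ passes to subsequences. By \eqref{eq:weight}, it also passes to any sequence $v_n'\le v_n$ with $S_n(v_n')$ bounded.

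\begin{lemma}[Compactness]\label{lem:comp}
If $(w_n)_n\subset H^1_0(\Omega;\R^d)$ and $\|v_ne(w_n)\|_{L^2}$ is bounded, then a subsequence generates some pair $(w,K)$.
\end{lemma}

\begin{proof}
We have $\int(1-v_n)|\nabla v_n|\le S_n(v_n)$. By the coarea formula there are $s_n\in(\frac14,\frac12)$ such that the sets $A_n:=\{v_n>s_n\}$ have bounded perimeter. We apply Theorem~\ref{thm:comp} to $w_n\chi_{A_n}$ on $\Omega'$. Since $|\Omega'\setminus A_n|\to0$, the convergence in measure follows, and the weak convergence of $v_ne(w_n)$ follows from \eqref{eq:weight}. If $|P_j\setminus\Omega|>0$, then $a_n^j$ converges, because $w_n=0$ outside $\Omega$. This can happen for only one index, which we call $0$. We replace $a_n^0$ by $0$ and add its limit to $w$ on $P_0$.
\end{proof}

\subsection{From phase fields to cells}

\begin{lemma}[Discretization]\label{lem:grid}
Let $M\ge1$ and $\theta\in(0,1)$. There are $\kappa,M'>0$, depending only on $\theta$, $M$, and $\Omega$, with the following property. For $\eps\in(0,1]$ and $v\in\V$ with $S_\eps(v)\le M$ there are $h\in[\kappa\eps,\eps]$, a cell set $G$, and $\bar v\in\V$ such that:
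\begin{itemize}
\item[(i)] At most $M'h^{1-d}$ cells are not in $G$.
\item[(ii)] $\bar v\le v$, $\bar v=0$ on $3q$ for each cell $q\not\subset G$, and $\mu_\eps(\bar v)(A)\le\mu_\eps(v)(A)+\theta$ for all Borel sets $A$.
\item[(iii)] For each $w\in H^1_0(\Omega;\R^d)$ with $\|ve(w)\|^2_{L^2}\le M$ there are $f\in C_c^\infty(\Omega;\R^d)$ and a set $Z$ such that $m(G)\le M'$ and $|Z|+\|f-w\|_{L^2(\R^d\setminus Z)}\le M'h$. Moreover, $f=0$ on each cell $q$ with $3q\not\subset\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $b\in(0,\frac18)$ with $(1-4b)^{-2}M\le M+\theta/4$. Let $\delta\in(0,b)$ be small, depending on $b$, $\theta$, $M$, and $\Omega$, and write $q^*:=9q$. We call a cell \emph{rough} if $\int_{q^*}|\nabla v|>\delta h^{d-1}$. We call it \emph{low} if it is not rough and the mean of $v$ over $q^*$ is less than $b$. All other cells are \emph{good}, and $G$ is their union.

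\smallskip
\noindent\emph{Step 1: Choice of $h$.} Let $h_j:=2^{-j}\eps$, let $N_j$ be the number of rough cells for $h=h_j$, and let $\alpha:=9^{-d}\delta/2$. For a rough cell, the set $\{|\nabla v|>\alpha/h_j\}$ contributes at least $\delta h_j^{d-1}/2$ to the integral over $q^*$. Summing a geometric series, we find
\begin{align*}
\sum_{j\ge0}\eps h_j^{d-2}N_j\le\frac{C\eps}\delta\int|\nabla v|\sum_{j\ge0}\frac1{h_j}\chi_{\{1/h_j<|\nabla v|/\alpha\}}\le\frac{C\eps}{\delta^2}\int|\nabla v|^2\le\frac{CM}{\delta^2}.
\end{align*}
Hence there is $j\le CM\delta^{-3}$ such that $h:=h_j$ and $N:=N_j$ satisfy
\begin{align}\label{eq:rough}
\eps h^{d-2}N\le\delta .
\end{align}
This defines $\kappa$ and gives $N\le h^{1-d}$. A low cell has $\mu_\eps(v)(q^*)\ge ch^d/\eps$, so there are at most $CM\kappa^{-1}h^{1-d}$ low cells. This proves (i).

\smallskip
\noindent\emph{Step 2: Modification of the phase field.} For a finite family $\mathcal Q$ of cells let
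\begin{align}\label{eq:cutoff}
y_{\mathcal Q}:=\min\Big\{1,\tfrac1h\dist\big(\cdot,\textstyle\bigcup_{q\in\mathcal Q}3q\big)\Big\},\qquad\text{so that}\qquad S_\eps(y_{\mathcal Q})\le C\eps h^{d-2}\#\mathcal Q ,
\end{align}
where we used $h\le\eps$. Let $v_h(x)$ be the mean of $v$ over $x+[-h,h]^d$, and set
\begin{align*}
v':=\frac{(v-4b)^+}{1-4b},\qquad z:=\min\Big\{1,\frac{(v_h-2b)^+}{1-4b}\Big\},\qquad\bar v:=\min\{v',z,y_{\mathcal Q}\},
\end{align*}
with $\mathcal Q$ the family of rough cells. Then $\bar v\le v'\le v$ and $\mu_\eps(v')\le(1-4b)^{-2}\mu_\eps(v)$. If $q$ is low, Poincar\'e's inequality gives $v_h\le b+C\delta\le2b$ on $3q$. Hence $\bar v=0$ on $3q$ for all cells which are not good.

It remains to estimate $\mu_\eps(z)(A_0)$, where $A_0:=\{z<v'\}\subset\{v-v_h>2b\}$. If $q$ is not rough, Poincar\'e's inequality gives $|A_0\cap q|\le C\delta b^{-1}h^d$. By Jensen's inequality, the density of $\mu_\eps(z)$ on $q$ is at most $Ch^{-d}\mu_\eps(v)(q^*)$. These cells therefore contribute at most $C\delta b^{-1}M$. On rough cells we use $|\nabla z|\le C/h$ and \eqref{eq:rough}, and obtain a contribution of at most $C\delta$. Also $S_\eps(y_{\mathcal Q})\le C\delta$. For small $\delta$ this proves (ii).

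\smallskip
\noindent\emph{Step 3: Modification of the displacement.} Let $q$ be good. By the coarea formula there is $s\in(b/4,b/2)$ such that the perimeter of $\{v>s\}$ in $q^*$ is at most $4b^{-1}\int_{q^*\cap\{v<1/2\}}|\nabla v|$. By Poincar\'e's inequality, $|q^*\cap\{v\le s\}|\le C\delta b^{-1}h^d$. We apply \eqref{eq:KP} to $w\chi_{\{v>s\}}$ on $q^*$ and add $q^*\cap\{v\le s\}$ to the exceptional set. This gives a rigid motion $a_q^*$ and a set $\omega_q$ with
\begin{align}\label{eq:goodcell}
\|w-a_q^*\|_{L^2(q^*\setminus\omega_q)}\le Cb^{-1}h\|ve(w)\|_{L^2(q^*)},\qquad|\omega_q|\le C\delta b^{-1}h^d .
\end{align}
We also have $|\omega_q|\le Cb^{-1}h\int_{q^*\cap\{v<1/2\}}|\nabla v|+|q^*\cap\{v<\frac12\}|$. Summing over the good cells, we obtain $\sum_q|\omega_q|\le CM(h/b+\eps)$.

For a cell $q'$ with $5q'\subset\Omega$ which touches a good cell $q''$, we put $a_{q'}:=a^*_{q''}$ for one such $q''$. For all other cells we put $a_{q'}:=0$. If $q$ is good and $q'$ touches $q$, we claim that
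\begin{align}\label{eq:neighbor}
\|a_{q'}-a_q^*\|_{L^\infty(q)}\le Cb^{-1}h^{1-\frac d2}\|ve(w)\|_{L^2(13q)}.
\end{align}
If $5q'\subset\Omega$, we compare the estimates \eqref{eq:goodcell} for $q$ and $q''$ on $q'\setminus(\omega_q\cup\omega_{q''})$ and use \eqref{eq:affine}. Otherwise $|q^*\setminus\Omega|\ge c_\Omega h^d$, since $\Omega$ is Lipschitz, and we use \eqref{eq:goodcell} on $q^*\setminus(\Omega\cup\omega_q)$, where $w=0$. In both cases $\delta$ has to be small.

Let $f:=\sum_{q'}\psi_{q'}a_{q'}$, where $(\psi_{q'})$ is a smooth partition of unity with $\operatorname{supp}\psi_{q'}\subset2q'$ and $|\nabla\psi_{q'}|\le C/h$. Then $f=0$ on $q$ if $3q\not\subset\Omega$. On a good cell $q$, the quantity $|f-a_q^*|+h|e(f)|$ is bounded by the right-hand side of \eqref{eq:neighbor}. Summing over $q$ and using \eqref{eq:goodcell}, we obtain (iii), with $Z$ the union of the sets $\omega_q$ and of the cells which are not good.
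\end{proof}

\subsection{Separation of the crack faces}
At $\Hd$-a.e.\ point $x$ of a rectifiable set $\Gamma$, the approximate tangent plane divides $B_\rho(x)$ into two half balls $B_\rho^\pm(x)$. If $x\in\partial\Omega$, we let $B_\rho^+(x)$ be the one on the side of $\Omega$.

\begin{proposition}[Separation]\label{prop:sep}
Let $\Gamma$ be a finite union of generated sets, and let $\theta\in(0,1)$. Along a subsequence there are $\hat v_n\in\V$ and a Borel set $\Gamma'\subset\Gamma$ with
\begin{align*}
\hat v_n\le v_n,\qquad\mu_n(\hat v_n)(A)\le\mu_n(v_n)(A)+\theta\ \text{ for all Borel sets }A,\qquad\Hd(\Gamma\setminus\Gamma')\le\theta,
\end{align*}
and with the following property. For every $x_0\in\Gamma'$ and all sufficiently small $\rho$ there are, for large $n$, Lipschitz functions $\varphi_n\colon B_\rho(x_0)\to[0,1]$ such that:
\begin{itemize}
\item[(i)] $\hat v_n\nabla\varphi_n=0$ a.e., and $\eta_n\|\nabla\varphi_n\|_{L^2}^2\to0$.
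\item[(ii)] Every subsequence of $(\varphi_n)_n$ has a further subsequence which converges in $L^1$ to the characteristic function of a set of finite perimeter.
\item[(iii)] $\limsup_n\|\varphi_n-\chi_{B_\rho^+(x_0)}\|_{L^1(B_\rho(x_0))}=o(\rho^d)$ as $\rho\to0$.
\item[(iv)] If $x_0\in\partial\Omega$, then $\varphi_n=0$ outside $\Omega$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: Definition of $\hat v_n$.} Let $\Gamma=K_1\cup\dots\cup K_N$, with generating sequences $(w_n^i)_n$. We apply Lemma~\ref{lem:grid} with $\theta/2$ and a common bound $M$, and obtain $h_n$, $G_n$, $\bar v_n$, and functions $f_n^i$ with $f_n^i-w_n^i\to0$ in measure. Along a subsequence, the measures $\Hd|_{\partial G_n}$ converge weakly$^*$ to a finite measure $\mu$.

For a small $\vartheta$, let $U_n^i\subset G_n$ be given by Proposition~\ref{prop:rigid} for $f_n^i$. By \eqref{eq:cut},
\begin{align}\label{eq:cutn}
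\Hd(\partial U_n^i\setminus\partial G_n)+|G_n\setminus U_n^i|\le CM'\vartheta .
\end{align}
Let $\mathcal Q_n$ be the family of cells which have a face in $\partial U_n^i\setminus\partial G_n$ for some $i$, and set $\hat v_n:=\min\{\bar v_n,y_{\mathcal Q_n}\}$. By \eqref{eq:cutoff} and \eqref{eq:cutn}, $S_n(y_{\mathcal Q_n})\le CNM'\vartheta/\kappa$, which is at most $\theta/2$ for small $\vartheta$. We note that
\begin{align}\label{eq:vanish}
\hat v_n=0\quad\text{on every cell which touches $U_n^i$ but is not contained in it.}
\end{align}
Indeed, such a cell shares a vertex with a cell of $U_n^i$. Join the two by a path through faces, using only cells at this vertex. The first cell of the path outside $U_n^i$ is either not in $G_n$ or belongs to $\mathcal Q_n$, and it touches the given cell.

From now on we treat one index $i$ and drop it from the notation.

\smallskip
\noindent\emph{Step 2: The trimmed part avoids most of the crack.} The sets $U_n$ have bounded perimeter. Along a subsequence, their complements converge locally in measure to a set $V$. By \eqref{eq:cutn} and lower semicontinuity,
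\begin{align*}
|V|\le CM'\vartheta,\qquad|D\chi_V|\le\mu+\nu\quad\text{for a measure $\nu$ with }\nu(\R^d)\le CM'\vartheta .
\end{align*}
We claim that, for small $\vartheta$, the set $V$ has density zero at all points of $K$ outside a set of measure $\theta/N$.

Up to a set of measure $\theta/(2N)$, $K$ is covered by finitely many compact subsets of $C^1$ graphs. Let $K'$ be one of them, contained in a graph in direction $e$, and let $Z_\sigma:=\{x+te:x\in K',\ 0<|t|<\sigma\}$. At $\Hd$-a.e.\ $x\in K'$, the two traces of $\chi_V$ on the graph lie in $\{0,1\}$ and agree with the one-sided limits of the slice $t\mapsto\chi_V(x+te)$, see \cite[Theorem 3.108]{AFP}. If one trace equals $1$, then either the slice jumps at some $0<|t|<\sigma$, or it equals $1$ on an interval of length $\sigma$. The set of these points therefore has measure at most
\begin{align*}
C_{K'}\big(|D\chi_V|(Z_\sigma)+|V|/\sigma\big)\le C_{K'}\big(\mu(Z_\sigma)+CM'\vartheta(1+1/\sigma)\big).
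\end{align*}
The sets $Z_\sigma$ decrease to the empty set as $\sigma\to0$, and $\mu$ does not depend on $\vartheta$. Choosing first $\sigma$ and then $\vartheta$ proves the claim. We now fix $\vartheta$, and with it $L$, $\Lambda$, and $r_0$. We let $\Gamma'$ consist of the points of the sets $K_i$ at which the corresponding set $V$ has density zero, and below we remove a null set from it.

\smallskip
\noindent\emph{Step 3: Two-valuedness.} Let $(P_j)_j$, $a_n^j$, and $w$ be as in Definition~\ref{def:carry}. We use the structure of Caccioppoli partitions \cite[Theorem 4.17]{AFP} and the existence of traces on rectifiable sets \cite[Theorem 5.2]{DM}. For $\Hd$-a.e.\ $x_0\in K$ they provide indices $j^\pm$ and vectors $w^\pm$ such that $P_{j^\pm}$ has density one in $B^\pm_\rho(x_0)$ as $\rho\to0$ and $w$ has the approximate limit $w^\pm$ there. If $j^+=j^-$, then $w^+\ne w^-$. Set $b_n^\pm:=a_n^{j^\pm}+w^\pm$. If $x_0\in\partial\Omega$, then $b_n^-=0$. For every $\gamma'>0$ we have
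\begin{align}\label{eq:twosides}
\limsup_{n\to\infty}\big|B_\rho^\pm(x_0)\cap\{|f_n-b_n^\pm|>\gamma'\}\big|=o(\rho^d)\qquad\text{as }\rho\to0 .
\end{align}
After a diagonal extraction, the normalized differences $(a_n^j-a_n^k)/\|a_n^j-a_n^k\|_{L^\infty(\Omega')}$ converge to nonzero rigid motions for all $j\ne k$. We discard their zero sets, which are $\Hd$-negligible. For each remaining $x_0$ there is $\gamma>0$ such that
\begin{align}\label{eq:apart}
|b_n^+-b_n^-|\ge4\gamma\qquad\text{in a fixed neighborhood of $x_0$, for large $n$.}
\end{align}

Let $\rho\le r_0$ and $x\in U_n\cap B_{2\rho}(x_0)$. By \eqref{eq:attach} there is a rigid motion $a$ with $a(x)=f_n(x)$ and $|f_n-a|\le\Lambda\sqrt\rho$ on a subset of $B_{(L+2)\rho}(x_0)$ of measure $2^{-d-1}\rho^d$. Let $\rho$ be small and $n$ large, independently of $x$. Then \eqref{eq:twosides} shows that, for one of the two signs, $|f_n-b_n^\pm|\le\gamma'$ on at least a quarter of this subset. By \eqref{eq:affine}, $|f_n(x)-b_n^\pm(x)|\le C_L(\gamma'+\Lambda\sqrt\rho)$. Choosing first $\gamma'$ and then $\rho$ small, we conclude that
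\begin{align}\label{eq:twovalued}
|f_n-b_n^+|\le\gamma\quad\text{or}\quad|f_n-b_n^-|\le\gamma\qquad\text{at every point of }U_n\cap B_{2\rho}(x_0).
\end{align}

\smallskip
\noindent\emph{Step 4: Definition of $\varphi_n$.} By \eqref{eq:apart} and the continuity of $f_n$, the same alternative in \eqref{eq:twovalued} holds throughout each cell of $U_n$ contained in $B_{2\rho}(x_0)$, and on any two such cells which touch. Let $A_n$ be the union of the cells with the sign $+$. Using the distance in the maximum norm, we define
\begin{align*}
\varphi_n:=\big(1-2h_n^{-1}\dist(\cdot,A_n)\big)^+\qquad\text{in }B_\rho(x_0).
\end{align*}
Outside a null set, the gradient of $\varphi_n$ and the values of $\varphi_n$ in $(0,1)$ occur only in cells which touch $A_n$ and are not contained in $U_n$. On these cells $\hat v_n=0$ by \eqref{eq:vanish}, and there are $O(h_n^{1-d})$ of them. Hence $\|\nabla\varphi_n\|_{L^1}$ is bounded, $|\{0<\varphi_n<1\}|\to0$, and $\eta_n\|\nabla\varphi_n\|^2_{L^2}\le C\eta_n/(\kappa\eps_n)\to0$. This gives (i) and (ii). Property (iii) follows from \eqref{eq:twosides}, since $V$ has density zero at $x_0$. Finally, if $x_0\in\partial\Omega$, then $b_n^-=0$, and so $|f_n|\ge3\gamma$ on $A_n$. By Lemma~\ref{lem:grid}(iii), each cell $q\subset A_n$ satisfies $3q\subset\Omega$, which gives (iv).
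\end{proof}

\begin{lemma}[Lower semicontinuity of the surface energy]\label{lem:lsc}
If $(v_n)_n$ carries $\Gamma$, then $\Hd(\Gamma\cap O)\le\liminf_n\mu_n(v_n)(O)$ for every open set $O\subset\R^d$. In particular, $\Hd(\Gamma)<\infty$.
\end{lemma}

\begin{proof}
We may assume that the lower limit is a limit and, by monotone convergence, that $\Gamma$ is a finite union of generated sets. We apply Proposition~\ref{prop:sep}. By (iii) and the lower semicontinuity of the perimeter, for a.e.\ $x_0\in\Gamma'\cap O$ and small $\rho$, any limit $\chi_E$ of the functions $\varphi_n$ satisfies
\begin{align*}
\Hd(\partial^*E\cap B_\rho(x_0))\ge(1-\theta)\Hd(\Gamma\cap B_\rho(x_0)).
\end{align*}
We cover $\Gamma'\cap O$, up to measure $\theta$, by finitely many disjoint balls of this kind contained in $O$. Summing \eqref{eq:ATliminf} for $\hat v_n$ over these balls, we get $(1-\theta)(\Hd(\Gamma\cap O)-2\theta)\le\lim_n\mu_n(v_n)(O)+\theta$. We conclude by letting $\theta\to0$.
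\end{proof}

\subsection{Mutual recovery sequences}
The following result plays the role of the mutual recovery lemma in \cite[Section 5]{FrMa}. It provides the correction $\zeta_n$ which will be added to the given displacements.

\begin{theorem}[Mutual recovery sequence]\label{thm:mutual}
Suppose that $(v_n)_n$ carries $\Gamma$. Let $\zeta\in\X$ and $\theta>0$. Along a subsequence there are $\zeta_n\in H^1_0(\Omega;\R^d)$ and $\tilde v_n\in\V$ with $\tilde v_n\le v_n$, and there is $\xi\in L^2(\Omega;\Sym)$ with $\|\xi-e(\zeta)\|_{L^2}\le\theta$, such that
\begin{gather}
(\tilde v_n^2+\eta_n)^{1/2}e(\zeta_n)\to\xi\quad\text{strongly in }L^2(\Omega;\Sym),\label{eq:mut1}\\
\limsup_{n\to\infty}\big(S_n(\tilde v_n)-S_n(v_n)\big)\le\Hd(J_\zeta\setminus\Gamma)+\theta .\label{eq:mut2}
\end{gather}
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:dens} and \ref{lem:lsc} we may assume that $\zeta\in SBV^2\cap L^\infty$ and that $\Gamma$ is a finite union of generated sets. Let $\sigma\in(0,\frac12)$, and let $\hat v_n$ and $\Gamma'$ be given by Proposition~\ref{prop:sep} with $\sigma$ in place of $\theta$. Below, $C$ depends only on $\Omega$ and $\zeta$.

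\smallskip
\noindent\emph{Step 1: Covering.} Through $\Hd$-a.e.\ $x\in J_\zeta\cap\Gamma'$ there passes a hypersurface $\Sigma$, tangent at $x$ to both $J_\zeta$ and $\Gamma$, such that
\begin{align*}
\Hd\big((J_\zeta\triangle\Sigma)\cap B_\rho(x)\big)+\int_{B_\rho(x)}|\nabla\zeta|^2=o(\rho^{d-1}).
\end{align*}
We take $\Sigma$ of class $C^1$ if $x\in\Omega$, and $\Sigma=\partial\Omega$ if $x\in\partial\Omega$. Let $\Sigma^\pm$ be the two sides of $\Sigma$ near $x$. Reflecting across the graph $\Sigma$, we extend $\zeta|_{\Sigma^\pm}$ to functions $\zeta^\pm\in SBV^2(B_\rho(x);\R^d)\cap L^\infty$ which do not jump on $\Sigma$. If $x\in\partial\Omega$, then $\zeta^-=0$.

By the Vitali--Besicovitch theorem, there are finitely many disjoint balls $B_k=B_{\rho_k}(x_k)$, $1\le k\le N$, which cover $J_\zeta\cap\Gamma'$ up to measure $\sigma$ and have the following properties. We have $\sum_k\rho_k^{d-1}\le C$, and $B_k\subset\Omega$ if $x_k\in\Omega$. Moreover,
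\begin{align}\label{eq:balls}
\Hd(J_{\zeta_k^\pm}\cap B_k)+\int_{B_k}|\nabla\zeta_k^\pm|^2+\Hd\big(J_\zeta\cap B_k\setminus(1-\sigma)B_k\big)\le C\sigma\rho_k^{d-1}.
\end{align}
Finally, along a subsequence, the functions $\varphi_n^k$ from Proposition~\ref{prop:sep} converge to $\chi_{E_k}$, where $|(E_k\triangle\Sigma_k^+)\cap B_k|\le\sigma^2\rho_k^d$. If $x_k\in\partial\Omega$, then $E_k\subset\Omega$.

\smallskip
\noindent\emph{Step 2: Splitting of the competitor.} By Fubini's theorem there is a ball $B_k'$, concentric with $B_k$ and with $(1-\sigma)B_k\subset B_k'\subset B_k$, such that the traces of $\chi_{E_k}$ and $\chi_{\Sigma_k^+}$ on $\partial B_k'$ differ on a set of measure at most $\sigma\rho_k^{d-1}$. Choose $\psi_k\in C_c^\infty(B_k';[0,1])$ with $\psi_k=1$ outside a shell along $\partial B_k'$ which is so thin that it contains a part of $\partial^*E_k$ of measure at most $\sigma\rho_k^{d-1}$. Define $\zeta':=\zeta_k^-+(\zeta_k^+-\zeta_k^-)\chi_{E_k}$ in $B_k'$ and $\zeta':=\zeta$ elsewhere, and set
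\begin{align*}
z^k:=\psi_k(\zeta_k^+-\zeta_k^-)\quad(1\le k\le N),\qquad z^0:=\zeta'-\sum_{k=1}^Nz^k\chi_{E_k}.
\end{align*}
All these functions are in $SBV^2\cap L^\infty$, and $z^0$ vanishes outside $\Omega$. In $B_k'$ we have $z^0=\zeta_k^-+(1-\psi_k)(\zeta_k^+-\zeta_k^-)\chi_{E_k}$. Hence $z^0$ jumps only on $J_\zeta\setminus\bigcup_kB_k'$, on the sets $J_{\zeta_k^\pm}$, on the parts of $\partial^*E_k$ in the shells, and on the parts of $\partial B_k'$ where the two traces differ. With \eqref{eq:balls} we obtain
\begin{align}\label{eq:split}
\sum_{k=0}^N\Hd(J_{z^k})\le\Hd(J_\zeta\setminus\Gamma)+C\sigma,\qquad\|\nabla\zeta'-\nabla\zeta\|_{L^2}^2\le C\sigma .
\end{align}
Note also that $\nabla\zeta'=\nabla z^0+\sum_{k\ge1}\chi_{E_k}\nabla z^k$ a.e.

\smallskip
\noindent\emph{Step 3: Definition of the sequence.} We apply Lemma~\ref{lem:rec}, with error $\sigma/(N+1)$, to $z^0$ in $\Omega$ and to $z^k$ in $B_k$. This gives $Z^k$, $z_n^k$, and $y_n^k$. We set
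\begin{align*}
\zeta_n:=z_n^0+\sum_{k=1}^N\varphi_n^kz_n^k,\qquad\tilde v_n:=\min\{\hat v_n,y_n^0,\dots,y_n^N\}.
\end{align*}
The function $\zeta_n$ is Lipschitz, and it vanishes outside $\Omega$ by Proposition~\ref{prop:sep}(iv). The subadditivity of $S_n$ and \eqref{eq:split} give \eqref{eq:mut2} with $C\sigma$ in place of $\theta$. In particular, $\tilde v_n\to1$ in measure. Since the functions $z_n^k$ are uniformly bounded, $\eta_n\|\nabla\zeta_n\|_{L^2}^2\to0$. On $\{\tilde v_n>0\}$ we have $\nabla\varphi_n^k=0$, and therefore
\begin{align*}
\nabla\zeta_n=Z^0+\sum_{k=1}^N\varphi_n^kZ^k\qquad\text{a.e.\ on }\{\tilde v_n>0\}.
\end{align*}
By dominated convergence, \eqref{eq:mut1} holds with $\xi$ the symmetric part of $Z^0+\sum_{k\ge1}\chi_{E_k}Z^k$. By \eqref{eq:split}, $\|\xi-e(\zeta)\|_{L^2}\le C\sqrt\sigma$. We conclude by choosing $\sigma$ small.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

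\subsection{A priori estimates and the incremental scheme}
Let $(u,p,v)$ satisfy Definition~\ref{def:pf}(i), (ii), (iv), and the condition at $t=0$ in (iii), with $\delta\le1$. Write $c(t):=(v(t)^2+\eta_\eps)^{1/2}$ and $E(t):=E_\eps(u(t),p(t),v(t))$. Testing with $(g(0),y_\eps[\Gamma_0])$ gives $E(0)\le C$. By (iv), $\sup_tE\le C+C(\sup_tE)^{1/2}$. Since $c$ decreases in time, the flow rule then yields
\begin{align}\label{eq:apriori}
E(t)\le C,\qquad\|c(t)(p(t)-p(s))\|_{L^2}\le C(t-s)\qquad\text{for }s\le t,
\end{align}
with $C$ independent of $\eps$. Let $\varpi(s,t):=t-s+\int_s^t\|\dot g\|_{H^1}$. As $W$ is quadratic, \eqref{eq:apriori} implies that for $s\le t$, $0\le\tilde c\le c(t)$, and $\tilde u\in H^1(\Omega;\R^d)$,
\begin{align}\label{eq:shift}
\Big|\int_\Omega\tilde c^2\Big(W\big(e(\tilde u+g(t)-g(s)),p(t)\big)-W\big(e(\tilde u),p(s)\big)\Big)\Big|\le C\big(1+\|\tilde c\,e(\tilde u)\|_{L^2}\big)\varpi(s,t).
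\end{align}

\begin{proof}[Proof of Theorem \ref{thm:scheme}]
Since $\eta_\eps>0$, minimizers in \eqref{eq:scheme} exist by Korn's inequality and the direct method. Properties (i) and (ii) of Definition~\ref{def:pf} and the minimality at $t=0$ hold by construction. On $[t_k,t_{k+1})$ the chain rule gives
$\frac{\rm d}{{\rm d}t}E=\int_\Omega c^2(\partial_eW:e(\dot g)-\beta|\partial_pW|^2)$.
At $t_{k+1}$ the energy cannot jump upwards, because the left limit of $(u,v)$ is a competitor in \eqref{eq:scheme}. Hence (iv) holds without tolerance, and \eqref{eq:apriori}--\eqref{eq:shift} apply.

Let $t\in[t_k,t_{k+1})$, and let $(\tilde u,\tilde v)$ be a competitor in (iii). We may assume that its energy is at most $E(t)$. Using \eqref{eq:shift} twice and the minimality at $t_k$, we find
\begin{align*}
E(t)&\le E(t_k)+C\varpi(t_k,t)\le E_\eps(\tilde u-g(t)+g(t_k),p(t_k),\tilde v)+C\varpi(t_k,t)\\
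&\le E_\eps(\tilde u,p(t),\tilde v)+C\varpi(t_k,t).
\end{align*}
So (iii) holds with $\delta(\tau):=C\sup\{\varpi(s,t):0\le t-s\le\tau\}$.
\end{proof}

\subsection{Passage from diffuse to sharp cracks}
The energy argument in the following proof follows the scheme of \cite{FL,DFT,Gia}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We write $e_n(t):=e(u_n(t))$ and $\lambda_n(t):=S_n(v_n(t))$.

\smallskip
\noindent\emph{Step 1: Construction of the limit.} For $s\le t$, stability at time $s$ with the competitor $(u_n(s),v_n(t))$ gives $\lambda_n(s)\le\lambda_n(t)+\delta_n$. By Helly's theorem, along a subsequence $\lambda_n$ converges pointwise to a nondecreasing function $\lambda$. Let $I\subset[0,T]$ be a countable dense set which contains $0$, $T$, and the discontinuity points of $\lambda$.

By \eqref{eq:apriori}, Lemma~\ref{lem:comp}, and a diagonal argument, we may assume that for all $t\in I$ the sequence $u_n(t)-g(t)$ generates a pair $(w(t),K(t))$ with respect to $v_n(t)$, and that $c_n(t)p_n(t)\rightharpoonup p(t)$ in $L^2$. For $t\notin I$ we define $w(t)$, $K(t)$, and $p(t)$ in the same way, along a further subsequence depending on $t$. We set
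\begin{align*}
u(t):=g(t)+w(t),\qquad\Gamma(t):=\Gamma_0\cup\bigcup_{s\in I,\,s\le t}K(s),\qquad\hat\Gamma(t):=\Gamma(t)\cup K(t).
\end{align*}
By \eqref{eq:weight}, $c_n(t)e_n(t)\rightharpoonup e(u(t))$ along the respective subsequence.

The sequence $y_{\eps_n}[\Gamma_0]$ carries $\Gamma_0$. Indeed, $(z^0,J_{z^0})$ is generated by the products of $z^0$ with Lipschitz cut-off functions which vanish near $\Gamma_0$ and equal $1$ on $\{y_{\eps_n}[\Gamma_0]>0\}$. By irreversibility, $(v_n(t))_n$ therefore carries $\Gamma(t)$, and it carries $\hat\Gamma(t)$ along the subsequence chosen for $t$. Lemma~\ref{lem:lsc} gives
\begin{align}\label{eq:lower}
\Hd(\hat\Gamma(t))\le\lambda(t)\qquad\text{for all }t .
\end{align}

\smallskip
\noindent\emph{Step 2: Convergence at all times.} Let $s<t$, let $\bar u:=u_n(s)+g(t)-g(s)$, and let $B(\tilde u):=\int_\Omega c_n(t)^2W(e(\tilde u),p_n(t))$. Stability at time $t$ with the competitor $(\frac12(u_n(t)+\bar u),v_n(t))$ and the uniform convexity of $W$ give
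\begin{align*}
\|c_n(t)(e_n(t)-e(\bar u))\|_{L^2}^2\le C\big(B(\bar u)-B(u_n(t))+2\delta_n\big).
\end{align*}
Next we use \eqref{eq:shift}, the inequality $c_n(t)\le c_n(s)$, and stability at time $s$ with the competitor $(u_n(t)-g(t)+g(s),v_n(t))$. This yields
\begin{align*}
B(\bar u)&\le\int_\Omega c_n(s)^2W(e_n(s),p_n(s))+C\varpi(s,t)\\
&\le B(u_n(t))+\lambda_n(t)-\lambda_n(s)+C\varpi(s,t)+\delta_n .
\end{align*}
Let $s\in I$, and let $(e^*,p^*)$ be any weak cluster point of $c_n(t)(e_n(t),p_n(t))$. By the last two estimates, \eqref{eq:apriori}, and \eqref{eq:weight},
\begin{align}\label{eq:cont}
\|e^*-e(u(s))\|_{L^2}^2+\|p^*-p(s)\|_{L^2}^2\le C\big(\lambda(t)-\lambda(s)+\varpi(s,t)\big).
\end{align}
If $t\notin I$, we let $s\nearrow t$ and see that the cluster point is unique. Hence, along the subsequence which does not depend on $t$,
\begin{align}\label{eq:weakall}
c_n(t)(e_n(t),p_n(t))\rightharpoonup(e(u(t)),p(t))\qquad\text{for all }t\in[0,T].
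\end{align}
Now \eqref{eq:cont} follows for all $s<t$. So $t\mapsto(e(u(t)),p(t))$ is bounded in $L^2$ and continuous at every $t\notin I$. Finally, we pass to the weak limit in
\begin{align*}
c_n(t)p_n(t)=-\beta\int_0^tc_n(t)\,\partial_pW(e_n(r),p_n(r))\,{\rm d}r,
\end{align*}
using \eqref{eq:weight}, \eqref{eq:weakall}, and dominated convergence. This gives the flow rule for $p$.

\smallskip
\noindent\emph{Step 3: Stability.} Fix $t$ and drop it from the notation. Let $\zeta\in\X$ and $\theta>0$. Let $\zeta_n$, $\tilde v_n$, and $\xi$ be given by Theorem~\ref{thm:mutual} for the crack $\hat\Gamma$, and set $\tilde c_n:=(\tilde v_n^2+\eta_n)^{1/2}\le c_n$. We test the stability with $(u_n+\zeta_n,\tilde v_n)$ and use the expansion
\begin{align*}
W(e+e',p)-W(e,p)=\partial_eW(e,p):e'+W(e',0).
\end{align*}
Since $\tilde c_n^2W(e_n,p_n)\le c_n^2W(e_n,p_n)$, we obtain
\begin{align*}
0\le\int_\Omega\Big(\partial_eW(\tilde c_ne_n,\tilde c_np_n):\tilde c_ne(\zeta_n)+W(\tilde c_ne(\zeta_n),0)\Big)+S_n(\tilde v_n)-S_n(v_n)+\delta_n .
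\end{align*}
In the first term, one factor converges weakly by \eqref{eq:weight} and \eqref{eq:weakall}, and the other converges strongly by \eqref{eq:mut1}. With \eqref{eq:mut2} we conclude that
\begin{align*}
0\le\int_\Omega\big(W(e(u)+\xi,p)-W(e(u),p)\big)+\Hd(J_\zeta\setminus\hat\Gamma)+\theta .
\end{align*}
Letting $\theta\to0$ gives \eqref{eq:stab} with $\hat\Gamma(t)$ in place of $\Gamma(t)$. For $t\in I$ the two sets coincide.

At $t=0$ we also apply Theorem~\ref{thm:mutual} to $y_{\eps_n}[\Gamma_0]$, along an arbitrary subsequence, and test with $(g(0)+\zeta_n,\tilde v_n)$. By \eqref{eq:profile},
\begin{align*}
\limsup_{n\to\infty}E_n(u_n(0),0,v_n(0))\le\int_\Omega W(e(g(0))+e(\zeta),0)+\Hd(J_\zeta\cup\Gamma_0)\qquad\text{for all }\zeta\in\X .
\end{align*}
By \eqref{eq:lower} and \eqref{eq:weakall}, the lower limit of the energies is at least $\mathcal E(0)$. This proves the initial minimality, and the choice $\zeta=w(0)$ shows that $E_n(u_n(0),0,v_n(0))\to\mathcal E(0)$.

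\smallskip
\noindent\emph{Step 4: Lower energy estimate.} Let $\hat{\mathcal E}(t):=\int_\Omega W(e(u(t)),p(t))+\Hd(\hat\Gamma(t))$. Take a partition $0=t_0<\dots<t_m=t$ with $t_0,\dots,t_{m-1}\in I$, and let $\Delta_ig$, $\Delta_ip$ be the increments over $[t_{i-1},t_i]$. We use \eqref{eq:stab} at time $t_{i-1}$ with $\zeta=w(t_i)-w(t_{i-1})$, whose jump set lies in $\hat\Gamma(t_i)$. This gives
\begin{align*}
\hat{\mathcal E}(t_{i-1})&\le\int_\Omega W\big(e(u(t_i))-e(\Delta_ig),p(t_i)-\Delta_ip\big)+\Hd(\hat\Gamma(t_i))\\
&=\hat{\mathcal E}(t_i)-\int_\Omega\big(\partial_eW:e(\Delta_ig)+\partial_pW:\Delta_ip\big)+\int_\Omega W(e(\Delta_ig),\Delta_ip),
\end{align*}
with the derivatives of $W$ evaluated at time $t_i$. We sum over $i$ and refine the partition. The quadratic terms vanish in the limit, since $g$ and $p$ are absolutely continuous. The linear terms converge by dominated convergence and the continuity found in Step 2. With the flow rule we obtain
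\begin{align}\label{eq:lowerenergy}
\hat{\mathcal E}(t)+\beta\int_0^t\!\!\int_\Omega|\partial_pW|^2\ge\mathcal E(0)+\int_0^t\!\!\int_\Omega\partial_eW:e(\dot g).
\end{align}

\smallskip
\noindent\emph{Step 5: Energy balance and strong convergence.} By Definition~\ref{def:pf}(iv), Step 3, \eqref{eq:weakall}, and dominated convergence, the upper limit of
\begin{align*}
\int_\Omega c_n(t)^2W(e_n(t),p_n(t))+\lambda_n(t)+\beta\int_0^t\!\!\int_\Omega c_n^2|\partial_pW(e_n,p_n)|^2
\end{align*}
is at most the right-hand side of \eqref{eq:lowerenergy}. By \eqref{eq:weakall}, \eqref{eq:lower}, and Fatou's lemma, the lower limit of each of the three terms is at least the corresponding term on the left-hand side of \eqref{eq:lowerenergy}. Hence equality holds in \eqref{eq:lowerenergy}, and each term converges. As $W$ is positive definite, the convergence in \eqref{eq:weakall} is strong, which is (i).

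Moreover, $\lambda(t)=\Hd(\hat\Gamma(t))$ for all $t$. If $t\notin I$, then $\lambda$ is continuous at $t$, and so
\begin{align*}
\Hd(\Gamma(t))\ge\sup_{s\in I,\,s<t}\lambda(s)=\lambda(t)=\Hd(\hat\Gamma(t)).
\end{align*}
Thus $K(t)\subset\Gamma(t)$ for every $t$, and $(u,p,\Gamma)$ is a Griffith evolution. By Lemma~\ref{lem:lsc}, every weak$^*$ cluster point of $\mu_n(v_n(t))$ dominates $\Hd|_{\Gamma(t)}$. Its mass is at most $\lambda(t)=\Hd(\Gamma(t))$, which gives (ii). Finally, (iii) holds by Definition~\ref{def:carry}.
\end{proof}

\appendix
\section{Approximation lemmas}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:dens}]
Let $(\zeta_k)_k$ be given by Theorem~\ref{thm:dens} on $\Omega'$, and let $D:=\Omega'\setminus\overline\Omega$. On $D$ we have $\zeta_k\to0$ in measure, $e(\zeta_k)\to0$ in $L^2$, and $\Hd(J_{\zeta_k}\cap D)\to0$. We apply Theorem~\ref{thm:korn} on each of the finitely many components of $D$. This gives $\bar\zeta_k\in H^1(D;\R^d)$ and sets $\omega_k$ with $\bar\zeta_k=\zeta_k$ in $D\setminus\omega_k$ and $\Hd(\partial^*\omega_k)+|\omega_k|\to0$. Since $\bar\zeta_k\to0$ in measure and $e(\bar\zeta_k)\to0$ in $L^2$, Korn's inequality shows that $\bar\zeta_k\to0$ in $H^1(D;\R^d)$. We extend these functions to $\Omega'$ in such a way that they tend to zero in $H^1(\Omega';\R^d)$.

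The function $(\zeta_k-\bar\zeta_k)\chi_\Omega$ belongs to $\X\cap SBV^2$, and its strain converges to $e(\zeta)$ in $L^2$. At $\Hd$-a.e.\ point of $\partial\Omega\setminus(J_{\zeta_k}\cup\partial^*\omega_k)$, the outer trace of $\zeta_k-\bar\zeta_k$ vanishes and agrees with the inner trace. Hence the jump set of $(\zeta_k-\bar\zeta_k)\chi_\Omega$ is contained in $J_{\zeta_k}\cup\partial^*\omega_k$. We take $k$ large and truncate each component at a high level. The truncation does not enlarge the jump set and changes the gradient by little in $L^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rec}]
Since $D$ is Lipschitz, there are diffeomorphisms, arbitrarily close to the identity in $C^1$, which map $\overline D$ into $D$. Composing $z$ with the inverse of one of them, we may assume that $z$ has compact support in $D$.

By the theorem of Cortesani and Toader \cite{CT}, there is a bounded sequence in $L^\infty$ which converges to $z$ in $L^1(D)$, with gradients converging in $L^2(D)$, and which has the following properties. Each element is of class $W^{1,\infty}$ outside a polyhedral hypersurface, and the upper limit of the areas of these hypersurfaces is at most $\Hd(J_z)$. We multiply by a fixed cut-off function which equals $1$ near the support of $z$. In this way we obtain a compact subset $\Sigma$ of a polyhedral hypersurface and a function $z'\in W^{1,\infty}(\R^d\setminus\Sigma;\R^d)$ with compact support in $D$ such that
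\begin{align*}
\|\nabla z'-\nabla z\|_{L^2}\le\theta,\qquad\Hd(\Sigma)\le\Hd(J_z)+\theta .
\end{align*}
Let $s_n:=\sqrt{\eps_n\eta_n}$, and set
\begin{align*}
Z:=\nabla z',\qquad y_n:=y_{\eps_n}[\Sigma],\qquad z_n:=z'\min\big\{1,\big(2s_n^{-1}\dist(\cdot,\Sigma)-1\big)^+\big\}.
\end{align*}
Then $z_n=z'$ on $\{y_n>0\}$ and $\eta_n\|\nabla z_n\|_{L^2}^2\le C\eta_n(1+1/s_n)\to0$. The bound on $S_n(y_n)$ follows from \eqref{eq:profile}.
\end{proof}

\end{document}
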